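\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cG}{\mathfrak{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1}. {\it #2}\par\noindent}

\title{The M\textsuperscript{c}Kernan--Prokhorov conjecture for threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for each $\epsilon>0$, the rationally connected threefolds $X$ carrying an $\epsilon$-lc pair $(X,B)$ with $-(K_X+B)$ nef form a bounded family. This is the three-dimensional case of a conjecture of M\textsuperscript{c}Kernan and Prokhorov, which was known up to isomorphism in codimension one. The result holds for generalised Calabi--Yau pairs, with no condition on the coefficients of the boundary or on the nef part. On the same class of threefolds we bound the Cartier indices of all $\bQ$-Cartier Weil divisors on $\bQ$-factorial models, and we construct generalised klt complements of bounded index.
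\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over the field of complex numbers.

A class of projective varieties is \emph{bounded} if its members are fibres of a single projective morphism of schemes of finite type. Among the varieties that the Minimal Model Program singles out, Fano varieties with controlled singularities are bounded by a theorem of Birkar~\cite{Bir21a}, whereas varieties with trivial canonical class are not, already in dimension two. Rationally connected varieties with nef anticanonical divisor lie between these two classes. Together with their logarithmic and generalised versions, they occur as bases of fibred Calabi--Yau manifolds. Their boundedness up to flops is the main input in the work of Birkar, Di Cerbo and Svaldi on elliptic Calabi--Yau manifolds~\cite{BDS}.

\subsection*{Boundedness for rationally connected Calabi--Yau pairs}

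The following conjecture goes back to M\textsuperscript{c}Kernan and Prokhorov~\cite[Conjecture~3.9]{MP}. We state it in the form of~\cite[Conjecture~1.6]{BDS}, which allows arbitrary coefficients.

\begin{conjecture}\label{mp.conj}
Let $d$ be a positive integer and let $\epsilon>0$. The rationally connected projective $d$-folds $X$ that admit an $\epsilon$-lc pair $(X,B)$ with $-(K_X+B)$ nef are bounded.
\end{conjecture}

The same statement is expected for generalised $\epsilon$-lc pairs with $K_X+B+M\equiv 0$, see~\cite[Conjecture~6.2]{BDS}. This contains Conjecture~\ref{mp.conj}, by taking $M=-(K_X+B)$.

Alexeev proved Conjecture~\ref{mp.conj} for surfaces~\cite{Ale}. For threefolds, after the partial results of~\cite{CDHJS}, it was proved up to isomorphism in codimension one in~\cite[Theorem~1.7]{BDS}. Birkar~\cite{Bir23} obtained this weaker conclusion in all dimensions and for generalised pairs. A variety in this class may have infinitely many small modifications, so that boundedness does not follow formally. Very recently, Fulin Xu~\cite{Xu} proved boundedness for rationally connected klt pairs with $K_X+B\sim_\bQ0$ and rational coefficients in a fixed DCC set. His result is unconditional in dimension three, and assumes the existence of good minimal models in higher dimension.

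Our main theorem settles both forms of the conjecture in dimension three.

\begin{theorem}\label{main.thm}
Let $\epsilon$ be a positive real number. Consider the normal projective varieties $X$ for which
\begin{enumerate}
\item $X$ is a rationally connected threefold,
\item there is a generalised $\epsilon$-lc pair $(X,B+M)$, and
\item $K_X+B+M\equiv0$.
\end{enumerate}
These varieties form a bounded family. In particular, Conjecture~\ref{mp.conj} holds for $d=3$.
\end{theorem}

Here $B$ has arbitrary real coefficients. The nef part is an arbitrary nef $\bR$-divisor on a higher model, and it need not be a positive combination of nef Cartier divisors.

Xu's proof goes through the Morrison--Kawamata--Totaro cone conjecture, which he establishes for the pairs he considers. That statement is false in the setting of Theorem~\ref{main.thm}. If $S$ is the blow-up of $\mathbb P^2$ at nine very general points, then $-K_S$ is nef, $S$ has infinitely many $(-1)$-curves, and its automorphism group is trivial, cf.~\cite{Tot}. The threefold $S\times\mathbb P^1$ satisfies our hypotheses and carries no klt Calabi--Yau pair. See~\cite{LSX} for a proposed replacement of the cone conjecture in this setting. Our proof uses neither the cone conjecture nor abundance.

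\begin{corollary}\label{log.cor}
The threefolds in Theorem~\ref{main.thm} have finitely many homeomorphism types. If the nonzero coefficients of $B$ are at least a fixed $\tau>0$, then the pairs $(X,B)$ are log bounded.
\end{corollary}

\begin{corollary}\label{fibr.cor}
Let $d$ be a positive integer and let $\epsilon>0$. Consider rationally connected generalised $\epsilon$-lc pairs $(X,B+M)$ of dimension $d$, with rational boundary and nef part and with $K_X+B+M\equiv0$. Those $X$ that admit a contraction $X\to Z$ with $\dim Z\le3$ and $-K_X$ big over $Z$ are bounded.
\end{corollary}

We do not prove Conjecture~\ref{mp.conj} for $d\geq4$, and we do not address the boundedness of Calabi--Yau manifolds asked in~\cite[Question~1.1]{BDS}. Our argument depends on the dimension through the classification of terminal singularities, the termination of flips, and the behaviour of the cubic form under a flip.

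\subsection*{Cartier indices and complements}

Let $\cG(d,\epsilon)$ be the set of rationally connected $d$-folds that satisfy conditions (2) and (3) of Theorem~\ref{main.thm}. The first part of the proof replaces the real data $B,M$ by rational data of bounded index.

\begin{theorem}\label{index.thm}
Let $d\le3$ and $\epsilon>0$. There is a positive integer $I=I(\epsilon)$ such that $ID$ is Cartier for every Weil divisor $D$ on every $\bQ$-factorial $X\in\cG(d,\epsilon)$.
\end{theorem}

\begin{theorem}\label{compl.thm}
Let $d\le 3$ and $\epsilon>0$. There is a positive integer $l=l(\epsilon)$ such that every $X\in\cG(d,\epsilon)$ carries a generalised klt pair $(X,B+M)$ with $K_X+B+M=0$, for which $lB$ is integral and $l$ times the nef part is Cartier.
\end{theorem}

The example of $S\times\mathbb P^1$ shows that the nef part cannot be dropped from Theorem~\ref{compl.thm}.

\subsection*{Strategy of proof of Theorem~\ref{main.thm}}

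In \S\ref{index.sect} we bound the number of divisors with log discrepancy slightly greater than $1$. This number is unchanged by small modifications, so it can be estimated on the bounded model supplied by~\cite{Bir23}. As in Shokurov's use of the difficulty, it controls the indices of terminal points, and this gives Theorem~\ref{index.thm}. A $(-K_X)$-flip increases $(-K_X)^3$. With bounded indices, this makes the anticanonical MMP terminate and proves Theorem~\ref{compl.thm}.

The key point, in \S\ref{pres.sect}, is to choose a bounded model of $X$ that depends on a given ample class $\alpha$. We move from $\alpha$ in the direction of $K_X$ until we reach a Fano type fibration, and we repeat this on the base. This is the tower construction of~\cite{BDS}, now directed by $\alpha$. The $K_X$-negative contractions play a related role in~\cite{Xu}. The outcome is that $\alpha$ is a \emph{non-negative} combination of boundedly many nef or effective divisors of bounded degree on a bounded smooth threefold $W$. The coefficients are not controlled. Nevertheless, after rescaling, $X$ is the ample model of an adjoint divisor on $W$ whose coefficients lie in a fixed compact polytope.

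In \S\ref{fam.sect} we show that such ample models are bounded, even when the adjoint divisors approach the boundary of the big cone. The induction on the polytope follows Shokurov and~\cite{BCHM}. The use of invariance of plurigenera in families follows~\cite{HMX,MST}. The new difficulty is that a nef divisor on the generic fibre need not be semiample, so it could lose nefness on a dense set of fibres. We exclude this by showing that, on a threefold, the volume function detects every extremal contraction.

\section{Preliminaries}

Our terminology is that of~\cite{KM,BCHM,BZ}. A \emph{birational contraction} is a birational map whose inverse contracts no divisor. Pull-backs by birational contractions are computed on a common resolution. We always take $0<\epsilon\le1$.

\subsection{Generalised pairs and Calabi--Yau structures}

A generalised pair $(X,B+M)$ consists of a normal projective variety $X$, an $\bR$-divisor $B\geq0$, and a nef $\bR$-divisor $M_U$ on a log resolution $\mu\colon U\to X$, such that $K_X+B+M$ is $\bR$-Cartier, where $M=\mu_*M_U$. Writing
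\[
K_U+B_U+M_U=\mu^*(K_X+B+M),
\]
its log discrepancies are those of $(U,B_U)$. The pair is \emph{NQC} if $M_U$ is a non-negative combination of nef Cartier divisors. When $K_X+B+M\equiv0$, the class of $M_U$ is determined by $B_U$, which leads to the following definition.

\begin{definition}
A \emph{Calabi--Yau structure} on a normal projective variety $X$ is a resolution $\mu\colon U\to X$ together with an $\bR$-divisor $B_U$, with snc support and coefficients less than $1$, such that
\[
B:=\mu_*B_U\geq0\qquad\text{and}\qquad M_U:=-(K_U+B_U)\text{ is nef}.
\]
We identify crepant birational choices of $(U,B_U)$, and we write $a(E):=a(E,U,B_U)$. The structure is \emph{$\epsilon$-lc} if $a(E)\geq\epsilon$ for all $E$. It has \emph{index $l$} if $lB_U$ is integral.
\end{definition}

Thus $\cG(d,\epsilon)$ is the set of rationally connected $d$-folds with an $\epsilon$-lc Calabi--Yau structure. A structure of index $l$ is $\frac1l$-lc. We use the following facts.

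\begin{enumerate}
\item[(S1)] A structure on $X$ is also a structure on the target of any birational contraction of $X$.
\item[(S2)] There are finitely many exceptional divisors $E$ over $X$ with $a(E)\le1$. Any set of them is the set of exceptional divisors of a projective birational morphism $Y\to X$ with $Y$ $\bQ$-factorial, and the structure is a structure on $Y$. If $X$ is $\bQ$-factorial and one divisor is extracted, then $\rho(Y/X)=1$. See~\cite[Lemma~4.6]{BZ}.
\item[(S3)] If $X$ is $\bQ$-factorial, then $a(E,X,0)\geq a(E)$ for all $E$, the class of $M$ is a limit of movable classes, and $-K_X=B+M$ is pseudo-effective.
\end{enumerate}

\subsection{Minimal model program}\label{mmp.sect}

\begin{lemma}\label{perturb.lem}
Let $(X,B+M)$ be a $\bQ$-factorial generalised $\epsilon$-lc pair and let $H$ be an ample $\bR$-divisor. There is $0\le\Delta\sim_\bR B+M+H$ such that $(X,\Delta)$ is $\frac\epsilon2$-lc and $a(E,X,\Delta)\le a(E,X,B+M)$ for all $E$.
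\end{lemma}

\begin{proof}
Choose a $\mu$-exceptional divisor $G\geq0$ with $-G$ ample over $X$. For $0<\eta\ll1$ the divisor $M_U+\mu^*H-\eta G$ is ample. Let $H'$ be a general effective representative of it with small coefficients, and set $\Delta=B+\mu_*H'$. The crepant boundary of $(X,\Delta)$ on $U$ is $B_U+\eta G+H'$.
\end{proof}

Let $D=K_X+B+M$ for a $\bQ$-factorial generalised klt pair. Lemma~\ref{perturb.lem} reduces (M1) and (M2) below to the case of ordinary pairs, cf.~\cite[\S4]{BZ}.

\begin{enumerate}
\item[(M1)] The cone and contraction theorems hold for $D$, and flips exist. A curve $C$ of minimal degree in a $D$-negative extremal ray satisfies $D\cdot C\geq-2\dim X$. A Cartier divisor that is trivial on such a ray descends to a Cartier divisor on the contraction.
\item[(M2)] If $D$ is nef and big, then it is semiample.
\item[(M3)] If $\dim X=3$ and the pair is NQC, then every $D$-MMP terminates~\cite{CT}.
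\end{enumerate}

The \emph{ample model} of a big $\bR$-divisor $D$ on $X$ is a birational contraction $X\dashrightarrow X'$ such that $p^*D\sim_\bR q^*H+F$ on a common resolution, where $H$ is ample on $X'$ and $F\geq0$ is $q$-exceptional. It is unique. It does not change if we rescale $D$, or if we pull $D$ back to a higher model and add an effective exceptional divisor.

The next lemma is a standard use of the length of extremal rays, cf.~\cite[Lemma~4.4]{BZ}.

\begin{lemma}\label{large.lem}
Let $D$ be the log canonical divisor of a $\bQ$-factorial NQC generalised klt threefold pair, and let $L_1,\dots,L_n$ be nef Cartier divisors. Suppose that $D+\sum\lambda_jL_j$ is big for some $\lambda_j\geq8$. Then $D+8\sum L_j$ is big and has the same ample model.
\end{lemma}

\begin{proof}
Run a $(D+7\sum L_j)$-MMP. By (M1), each step is trivial for every $L_j$, so the $L_j$ remain nef and Cartier. The same applies to a Mori fibre space, which is therefore excluded by the bigness of $D+\sum\lambda_jL_j$. By (M3) we reach a model where $P=D+7\sum L_j$ is nef. The nef divisors $P+\sum\nu_jL_j$, with all $\nu_j>0$, are simultaneously big and are trivial on the same curves. By (M2) they define the same contraction.
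\end{proof}

\begin{lemma}\label{cube.lem}
Let $X\dashrightarrow X^+$ be the $D$-flip of a small extremal contraction $X\to Z$ of a $\bQ$-factorial projective threefold, where $D$ is an $\bR$-divisor. Then $(D^+)^3>D^3$.
\end{lemma}

\begin{proof}
Let $a$ and $b$ be the pull-backs of $D$ and $D^+$ to the normalisation of the graph, and let $F=a-b$. The graph is finite over $X\times_ZX^+$, so $-F$ is ample over $Z$. By the negativity lemma $F$ is effective, and it is nonzero because the graph is not finite over $Z$. Its components map to points of $Z$, whence $F^3=(-F)^2\cdot F>0$. They also map to curves or points in both $X$ and $X^+$, whence $a^2\cdot F=b^2\cdot F=0$. Therefore
\[
b^3-a^3=-F\cdot a\cdot b=\tfrac12F^3>0.\qedhere
\]
\end{proof}

\subsection{Boundedness results}

We state the results of Birkar that we need.

\begin{theorem}[{\cite[Theorem~1.7]{Bir23}}]\label{codim.thm}
The set $\cG(d,\epsilon)$ is bounded in codimension one.
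\end{theorem}

By~\cite[Remark~2.14]{BDS}, the bounded models may be taken to be $\bQ$-factorial.

\begin{theorem}[{\cite[Theorem~1.1]{Bir23}, in its version for generalised pairs}]\label{base.thm}
Given $d,\epsilon$, there is $\delta>0$ with the following property. Let $X$ be a $d$-fold with an $\epsilon$-lc Calabi--Yau structure whose coefficients are rational, and let $X\to Z$ be a contraction with $-K_X$ big over $Z$. Then the generalised pair induced on $Z$ by the canonical bundle formula of~\cite{Fil} is $\delta$-lc. In particular, $Z$ has a $\delta$-lc Calabi--Yau structure.
\end{theorem}

\begin{theorem}[{\cite[Theorem~2.3]{Bir24}, see~\cite[Theorem~2.12]{BDS}}]\label{fano.thm}
Fix $d,r,\epsilon,\tau$. Let $(X,B+M)$ be a generalised $\epsilon$-lc pair of dimension $d$, and let $f\colon X\to Z$ be a contraction with $-K_X$ big over $Z$ and $K_X+B+M\sim_\bR f^*L$. Assume that there is a very ample divisor $A$ on $Z$ with $A^{\dim Z}\le r$ and $A-L$ ample. Let $0\le\Delta\le B$ have nonzero coefficients at least $\tau$. Then the pairs $(X,\Delta)$ are log bounded.
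\end{theorem}

\begin{theorem}[{\cite[Theorem~1.8]{Bir21a}}]\label{lct.thm}
Given $d,r,\epsilon$, there is $t>0$ with the following property. If $(X,\Delta)$ is a $\bQ$-factorial projective $\epsilon$-lc pair of dimension $d$, and $A$ is very ample with $A^d\le r$ and $A-\Delta$ ample, then $(X,(1+t)\Delta)$ is lc.
\end{theorem}

A nef divisor on $U$ \emph{descends} to a birational model $W$ if its pull-back to a common resolution is the pull-back of a divisor on $W$.

\begin{theorem}[{\cite[Theorem~1.5]{Bir21b}}]\label{descent.thm}
Fix $d,v$. Let $(U,\Sigma_U)$ be a projective log smooth pair of dimension $d$ with $\Sigma_U$ reduced. Let $N_1,\dots,N_k$ be nef Cartier divisors such that
\[
0<\vol\Big(K_U+\Sigma_U+\sum N_j\Big)\le v.
\]
Then there are a log smooth pair $(W,\Sigma)$ with $\Sigma$ reduced, a very ample divisor $A$ on $W$, and a birational map $W\dashrightarrow U$, such that
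\begin{itemize}
\item $\Sigma$ contains the exceptional divisors of $W\dashrightarrow U$ and the transform of $\Sigma_U$,
\item each $N_j$ descends to $W$, and
\item $A^d$, $\Sigma\cdot A^{d-1}$ and $N_j\cdot A^{d-1}$ are bounded in terms of $d,v$.
\end{itemize}
\end{theorem}

Finally, let $A$ be very ample on a normal $d$-fold and let $G$ be a prime divisor with $e=G\cdot A^{d-1}$. A general projection shows that $eA-G$ is linearly equivalent to an effective divisor. Hence, on a $\bQ$-factorial variety,
\begin{equation}\label{degree.eqn}
G\text{ pseudo-effective}\quad\Longrightarrow\quad(G\cdot A^{d-1})A-G\text{ pseudo-effective}.
\end{equation}

\section{Cartier indices and anticanonical minimal models}\label{index.sect}

\subsection{Boundedness of the index}

\begin{proof}[Proof of Theorem~\ref{index.thm}]
Curves need no argument, so let $d\in\{2,3\}$. Fix an $\epsilon$-lc structure on $X$. In this proof, constants depend only on $\epsilon$.

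\step{1}{We factor a terminal model of $X$ into boundedly many extremal contractions.}
Using (S2), extract one at a time all the exceptional divisors with $a(E)\le1$. We obtain extremal divisorial contractions of $\bQ$-factorial varieties
\[
Y=X_m\to X_{m-1}\to\dots\to X_0=X.
\]
Every exceptional divisor over $Y$ has $a(E)>1$, so $Y$ is terminal by (S3). By Theorem~\ref{codim.thm}, $Y$ is isomorphic in codimension one to a $\bQ$-factorial variety $Y'$ in a bounded family. The variety $Y'$ is terminal for the same reason as $Y$. Moreover, $m\le\rho(Y)=\rho(Y')$ is bounded.

\step{2}{There are constants $\delta\in(0,1)$ and $N$ such that at most $N$ exceptional divisors over $Y$ satisfy $a(E)\le1+\delta$.}
Choose a very ample divisor $A$ on $Y'$ of bounded volume, with $A+K_{Y'}$ ample. As $Y'$ is klt and bounded, $I_0K_{Y'}$ is Cartier for a constant $I_0$, see~\cite[\S2]{Bir19}. Lemma~\ref{perturb.lem} gives an $\frac\epsilon2$-lc pair $(Y',\Delta)$ with
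\[
\Delta\sim_\bR A-K_{Y'},\qquad a(E,Y',\Delta)\le a(E)\text{ for all }E.
\]
Since $2A-\Delta$ is ample, Theorem~\ref{lct.thm} gives a constant $0<\tau\le1$ such that $(Y',(1+2\tau)\Delta)$ is lc. Hence $(Y',(1+\tau)\Delta)$ is $\frac\epsilon4$-lc.

Set $\delta=\tau/((1+\tau)I_0)$, and let $E$ be exceptional over $Y$, equivalently over $Y'$, with $a(E)\le1+\delta$. Terminality gives $a(E,Y',0)\geq1+1/I_0$. Thus
\[
a(E,Y',(1+\tau)\Delta)=(1+\tau)\,a(E,Y',\Delta)-\tau\,a(E,Y',0)\le(1+\tau)(1+\delta)-\tau\Big(1+\frac1{I_0}\Big)=1.
\]
By~\cite[Corollary~1.4.3]{BCHM}, all these divisors can be extracted on a $\bQ$-factorial crepant model $Y''\to Y'$ of $(Y',(1+\tau)\Delta)$. The divisor
\[
4A-(K_{Y'}+(1+\tau)\Delta)\sim_\bR(3-2\tau)A+\tau(A+K_{Y'})
\]
is ample. Hence Theorem~\ref{fano.thm}, applied to the birational morphism $Y''\to Y'$, shows that $Y''$ is bounded. Its Picard number bounds the number of extracted divisors.

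\step{3}{The theorem holds for $Y$.}
If $d=2$, then $Y$ is smooth. Let $d=3$, and let $y\in Y$ be a point where $K_Y$ has index $r>4$. By the classification of terminal singularities~\cite{Mor}, the germ at $y$ is
\[
\big(x_1x_2+g(z^r,u)=0\big)\big/\tfrac1r(c,-c,1,0),\qquad \gcd(c,r)=1,\quad g\neq0.
\]
It is known that for $0<j<r$ there is a divisor over $y$ with discrepancy $j/r$, cf.~\cite{Sho}. To see this, give $z,u$ the weights $j/r,1$. Then $g(z^r,u)$ has a positive integral weight $k$. Give $x_1,x_2$ positive weights with sum $k$, the first being congruent to $cj/r$ modulo $\mathbb Z$. The exceptional divisor of this weighted blow-up is irreducible and reduced, and has discrepancy $j/r$.

By (S3) these divisors satisfy $a(E)\le1+j/r$. Step~2 then gives $\lfloor\delta r\rfloor\le N$, so $r$ is bounded. At a terminal threefold point of index $r$, the $r$-th multiple of every $\bQ$-Cartier Weil divisor is Cartier~\cite[\S5]{Kaw}. The claim follows.

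\step{4}{We descend the bound along $g\colon X_{i+1}\to X_i$.}
Let $E$ be the exceptional divisor, and let $b\le1-\epsilon$ be its coefficient in the boundary $B$ on $X_{i+1}$. We have
\[
P:=-(K_{X_{i+1}}+E)=(B-bE)+M+(1-b)(-E).
\]
The curves contracted by $g$ cover $E$ and span a single ray. Hence $B-bE$ is $g$-nef, and so is $M$ by (S3). Therefore $P\cdot C\geq\epsilon(-E\cdot C)>0$ for every contracted curve $C$.

We claim that $P\cdot C\le4$ for some contracted curve $C$. On the normalisation $S$ of $E$, adjunction shows that $-K_S-P|_S$ is $\bQ$-linearly equivalent to an effective divisor. If the general fibre of $S\to g(E)$ has dimension one, then one of its components $C$ satisfies $P\cdot C\le-K_S\cdot C\le2$. Otherwise $S$ is a surface and $P|_S$ is ample. For a general member $\Gamma$ of a very ample multiple of $P|_S$ we have $-K_S\cdot\Gamma\geq P\cdot\Gamma>0$. Bend and break~\cite[Theorem~5]{MM} then gives a curve $C$ with
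\[
P\cdot C\le4\,\frac{P\cdot\Gamma}{-K_S\cdot\Gamma}\le4.
\]
This proves the claim, and so $0<-E\cdot C\le4/\epsilon$.

Suppose that $J$ times every Weil divisor on $X_{i+1}$ is Cartier. Let $D$ be a Weil divisor on $X_i$, with strict transform $\widetilde D$. Then $g^*D=\widetilde D+cE$, where
\[
c=\frac{J\widetilde D\cdot C}{-JE\cdot C}.
\]
The numerator is an integer and the denominator is a positive integer at most $4J/\epsilon$. Thus $J'g^*D$ is Cartier for $J'=J\cdot\lfloor4J/\epsilon\rfloor!$. The contraction $g$ is negative for the generalised klt divisor $K_{X_{i+1}}+B+\eta E+M$, with $0<\eta\ll1$. Hence $J'D$ is Cartier by (M1). Since $m$ is bounded, the theorem follows from Step~3.
\end{proof}

\subsection{Complements of bounded index}

The following statement implies Theorem~\ref{compl.thm}.

\begin{proposition}\label{compl.prop}
Let $d\le3$, and let $I$ be as in Theorem~\ref{index.thm}. Every $X\in\cG(d,\epsilon)$ has a Calabi--Yau structure of index $I$.
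\end{proposition}

\begin{proof}
After taking a small $\bQ$-factorialisation, we may assume that $X$ is $\bQ$-factorial. Put $D=-K_X$, which is pseudo-effective, and let $H$ be an ample divisor with $D+H$ nef. For $\lambda>0$ the divisor $D+\lambda H$ is big. By Lemma~\ref{perturb.lem} and the relation $K_X+B+M=0$, a small positive multiple of it is $\bR$-linearly equivalent to $K_X+\Delta$, where $(X,\Delta)$ is klt and $\Delta$ is big. By~\cite{BCHM}, we may therefore run a $D$-MMP with scaling of $H$,
\[
X=X_0\dashrightarrow X_1\dashrightarrow X_2\dashrightarrow\cdots,
\]
and if it does not terminate, then the scaling numbers $\lambda_i$ tend to $0$. By (S1), every $X_i$ belongs to $\cG(d,\epsilon)$.

Suppose that this MMP does not terminate. Then $d=3$, and all steps after some $X_{i_0}$ are flips. We indicate by a subscript the model on which an intersection number is computed. By Theorem~\ref{index.thm} and Lemma~\ref{cube.lem}, the numbers $(D^3)_{X_i}$, for $i\geq i_0$, form a strictly increasing sequence in $I^{-3}\mathbb Z$. On the other hand, for $j\geq i\geq i_0$, each flip between $X_i$ and $X_j$ is negative or trivial for $D+\lambda_jH$. Hence
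\[
(D+\lambda_jH)^3_{X_i}\le(D+\lambda_jH)^3_{X_j}=\vol(D+\lambda_jH)\le\vol(D+H).
\]
Letting $j\to\infty$ gives $(D^3)_{X_i}\le\vol(D+H)$ for all $i\geq i_0$, a contradiction.

We thus reach a $\bQ$-factorial $V\in\cG(d,\epsilon)$ with $-K_V$ nef. Let $p\colon U\to X$ and $q\colon U\to V$ be a common log resolution, and write $K_U+B_U=q^*K_V$. The coefficients of $B_U$ are less than $1$ by (S3), and $IB_U$ is integral because $IK_V$ is Cartier. Since we ran a $(-K_X)$-MMP, we have $q^*K_V=p^*K_X+F$ with $F\geq0$. Hence $p_*B_U=p_*F\geq0$, and $(U,B_U)$ is the required structure.
\end{proof}

\section{Bounded presentations of ample divisors}\label{pres.sect}

\begin{definition}\label{pres.def}
Let $X$ be a $d$-fold with a Calabi--Yau structure of index $l$, and let $\alpha$ be an ample $\bR$-divisor on $X$. An \emph{$r$-bounded presentation} of $\alpha$ consists of a projective log smooth pair $(W,\Sigma)$ with $\Sigma$ reduced, a very ample divisor $A$, nef Cartier divisors $N_1,\dots,N_k$ on $W$, and a birational contraction $\phi\colon W\dashrightarrow X$, such that
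\begin{enumerate}
\item $k$, $A^d$, $\Sigma\cdot A^{d-1}$ and all the $N_j\cdot A^{d-1}$ are at most $r$;
\item the structure is crepant birational to a sub-pair $(W,B_W)$ with $\Supp B_W\subset\Sigma$ and $N_1\sim-l(K_W+B_W)$;
\item $\Sigma$ contains every $\phi$-exceptional divisor; and
\item $\alpha\sim_\bR\phi_*L$, where $L$ is a non-negative real combination of the $N_j$ and of the components of $\Sigma$.
\end{enumerate}
\end{definition}

The point of the next result is that $r$ does not depend on $\alpha$, although $W$ and $\phi$ do.

\begin{theorem}\label{pres.thm}
Let $d\in\{2,3\}$ and $l\geq2$. There is $r=r(l)$ such that, on a rationally connected $d$-fold with a Calabi--Yau structure of index $l$, every ample $\bR$-divisor has an $r$-bounded presentation.
\end{theorem}

We first record the consequence that is used on the base of a fibration.

\begin{lemma}\label{surf.lem}
Let $Z\in\cG(e,\delta)$ with $e\in\{1,2\}$, and let $\gamma$ be an ample $\bR$-divisor on $Z$. If $e=2$, assume Theorem~\ref{pres.thm} for surfaces. Then there are a very ample divisor $A_Z$ and Cartier divisors $G_1,\dots,G_n$, each of them nef or effective, such that
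\begin{itemize}
\item $\gamma\sim_\bR\sum g_jG_j$ with all $g_j\geq0$, and
\item $n$, $A_Z^e$ and the $G_j\cdot A_Z^{e-1}$ are bounded in terms of $\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
If $e=1$, then $Z=\mathbb P^1$ and there is nothing to prove. Let $e=2$. The surface $Z$ is $\bQ$-factorial, and by Proposition~\ref{compl.prop} it has a structure of bounded index. Take a bounded presentation of $\gamma$. A birational contraction of normal surfaces is a morphism, so we have $\phi\colon W\to Z$.

The divisor $\phi_*A$ is ample by Nakai's criterion. Write $\phi^*\phi_*A=A+\sum c_iE_i$, where the $E_i\subset\Sigma$ are the exceptional curves. The $c_i$ solve the non-degenerate linear system $\sum_ic_iE_i\cdot E_j=-A\cdot E_j$. Its size and its integer coefficients are bounded, because $(W,\Sigma)$ is log bounded. Thus the $c_i$ are bounded. It follows that $(\phi_*A)^2$ is bounded, as are the degrees with respect to $\phi_*A$ of the $\phi_*N_j$ and of the components of $\phi_*\Sigma$.

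By Theorem~\ref{index.thm}, Lemma~\ref{perturb.lem} and effective very ampleness~\cite[Theorem~1.1 and Lemma~1.2]{Kol}, a bounded multiple $A_Z$ of $\phi_*A$ is very ample. For the $G_j$, take bounded Cartier multiples of the nef divisors $\phi_*N_j$ and of the components of $\phi_*\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pres.thm}]
We prove the case $d=2$ first and then the case $d=3$, by the same argument. All bounds depend only on $l$.

\step{1}{We pass to a model whose canonical divisor is not pseudo-effective.}
Let $Y\to X$ be a $\bQ$-factorial model that extracts exactly the exceptional divisors with $a(E)<1$. Suppose that $K_Y$ is pseudo-effective. As $-K_Y=B_Y+M_Y$, we get $B_Y=0$ and $M_Y\equiv0$. The nef part is at most the pull-back of $M_Y$, so it is numerically trivial too. Hence $a(E,Y,0)=a(E)\geq1$ for all $E$. Then $Y$ is canonical with $K_Y\equiv0$, which is impossible for a rationally connected variety.

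\step{2}{We construct a Fano type fibration from $\alpha$.}
Let $\alpha_Y$ be the pull-back of $\alpha$, and set
\[
s=\sup\{s'\geq0\mid\alpha_Y+s'K_Y\text{ is pseudo-effective}\}.
\]
By Step~1 and the bigness of $\alpha_Y$, we have $0<s<\infty$. Since $\alpha_Y$ is semiample, there is a klt pair $(Y,\Delta)$ with $\Delta\sim_\bR\alpha_Y/s$. The boundary $\Delta$ is big, and $K_Y+\Delta$ is pseudo-effective but not big. By~\cite{BCHM}, this pair has a good minimal model $\psi\colon Y\dashrightarrow Y_1$. Let $f\colon Y_1\to Z$ be the associated contraction. Then $\dim Z<d$, the divisor $-K_{Y_1}$ is big over $Z$, and
\begin{equation}\label{decomp.eqn}
\alpha_Y\sim_\bR s(B_Y+M_Y)+\psi^*f^*\gamma+F.
\end{equation}
Here $\gamma$ is ample on $Z$, and $F\geq0$ is supported on the divisors contracted by $\psi$.

By (S1), the structure is a structure of index $l$ on $Y_1$. If $\dim Z>0$, Theorem~\ref{base.thm} gives $Z\in\cG(\dim Z,\delta)$ for some $\delta=\delta(l)$, and we choose $A_Z,G_1,\dots,G_n$ as in Lemma~\ref{surf.lem}. If $Z$ is a point, we take $\gamma=0$, $A_Z=0$ and $n=0$.

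\step{3}{The variety $Y_1$ has a very ample divisor $A_1$ of bounded volume, with respect to which $B_{Y_1}$, $M_{Y_1}$ and the $f^*G_j$ have bounded degree.}
Let $H$ be a general member of $|f^*A_Z|$. The generalised pair $(Y_1,B_{Y_1}+\frac12H+M_{Y_1})$ is $\frac1l$-lc, and its log canonical divisor is $\bQ$-linearly equivalent to $\frac12f^*A_Z$. By Theorem~\ref{fano.thm}, $(Y_1,\frac12H)$ is log bounded. We may thus choose $A_1$ so that $A_1^d$ and $f^*A_Z\cdot A_1^{d-1}$ are bounded.

By~\eqref{degree.eqn} on $Z$, the degrees of the $f^*G_j$ are bounded. Adjunction on a general complete intersection curve gives
\[
(B_{Y_1}+M_{Y_1})\cdot A_1^{d-1}=-K_{Y_1}\cdot A_1^{d-1}\le(d-1)A_1^d+2.
\]
Both summands are pseudo-effective, so both have bounded degree. As $lB_{Y_1}$ is integral, $\Supp B_{Y_1}$ also has bounded degree.

\step{4}{We make the nef part descend to a bounded resolution of $Y_1$.}
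Let $S$ be the reduced divisor on $Y_1$ formed by the components of $B_{Y_1}$ and of the $f^*G_j$ with $G_j$ effective. Take a log resolution $U\to Y_1$ of $(Y_1,S)$ on which the structure is defined. Let $\Sigma_U$ be the sum of the exceptional divisors and of the strict transform of $S$.

Consider the following nef Cartier divisors $N_1,\dots,N_k$ on $U$: the divisor $N_1=lM_U$, the pull-backs of the nef $G_j$, and the pull-back of $(2d+1)A_1$. The divisor $K_U+\Sigma_U+\sum N_j$ is big. Its volume is at most that of its push-forward to $Y_1$. The latter is bounded by Step~3 and~\eqref{degree.eqn}, since $-K_{Y_1}$ is pseudo-effective.

Let $(W,\Sigma)$ and $A$ be given by Theorem~\ref{descent.thm}. Since the pull-back of $(2d+1)A_1$ descends to $W$, the rigidity lemma shows that $\pi\colon W\to Y_1$ is a morphism. A $\pi$-exceptional divisor is either exceptional over $U$ or a component of $\Sigma_U$, so it lies in $\Sigma$. Since $N_1$ descends, the structure is crepant birational to a sub-pair $(W,B_W)$. We have $\Supp B_W\subset\Sigma$ and $B_W\le(1-\frac1l)\Sigma$.

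\step{5}{We arrange that $W\dashrightarrow Y$ is a birational contraction.}
Every prime divisor $E$ on $Y$ satisfies
\[
a\big(E,W,(1-\tfrac1l)\Sigma\big)\le a(E)\le1.
\]
All exceptional divisors over $W$ with log discrepancy at most $1$ for $(W,(1-\frac1l)\Sigma)$ are extracted by a sequence of blow-ups of strata, see the proof of~\cite[Proposition~2.36]{KM}. The length of this sequence is bounded in terms of $l$ and the number of strata of $\Sigma$. Replace $W$ by this blow-up, $\Sigma$ by its reduced preimage, and the $N_j$ by their pull-backs. For a suitable new $A$, the bounds of Step~4 persist. Now every prime divisor of $Y$ appears on $W$. Hence $W\dashrightarrow Y$ and $\phi\colon W\dashrightarrow X$ are birational contractions.

\step{6}{We check the conditions of Definition~\ref{pres.def}.}
Conditions (1) and (2) hold by construction. A $\phi$-exceptional divisor is either exceptional over $Y$, and then it is $\pi$-exceptional, or it was extracted in Step~1, and then it is a component of $B_W$. This proves (3).

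Let $B_W^+$ be the positive part of $B_W$, let $F_W$ be the strict transform of $F$, and set
\[
L=s\Big(B_W^++\frac1lN_1\Big)+\sum g_j\,\pi^*f^*G_j+F_W.
\]
The components of $F_W$ are $\pi$-exceptional. Each $\pi^*f^*G_j$ is either one of the nef divisors of Step~4, or is effective and supported on $\Sigma$. Thus $L$ is a non-negative combination of the required kind. By~\eqref{decomp.eqn}, its push-forward to $Y$ is $\bR$-linearly equivalent to $\alpha_Y$. This proves (4).
\end{proof}

\section{Ample models in families of threefolds}\label{fam.sect}

Let $\mathcal W\to T$ be a smooth projective morphism onto a smooth irreducible variety, whose fibres are rationally connected threefolds. Let $\Sigma=\sum_{i=1}^m\Sigma_i$ be a divisor with simple normal crossings over $T$, and let $N_1,\dots,N_k$ be Cartier divisors on $\mathcal W$. For $p=(b,c)\in[0,1)^m\times\bR_{\geq0}^k$, put
\[
D_p=K_{\mathcal W/T}+\sum b_i\Sigma_i+\sum c_jN_j.
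\]
We call a closed point $t\in T$ \emph{admissible} if all the $N_j$ are nef on the fibre $W_t$. We do not assume that the admissible points form a constructible set. We write $W$ for the geometric generic fibre. If there is an admissible point, then the $N_j$ are nef on $W$, by the openness of ampleness.

\subsection{Volumes and nefness}

\begin{lemma}\label{inv.lem}
If $t$ is admissible, then $\vol(W_t,D_p)=\vol(W,D_p)$ for every $p$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be ample over $T$. By continuity of the volume, it suffices to compare the volumes of $D_p+\eta\mathcal A$ for rational $p$ and rational $\eta>0$. The divisor $\sum c_jN_j+\eta\mathcal A$ is ample on $W_t$, hence over an affine neighbourhood of $t$. Choose a general effective $\bQ$-divisor $\Theta$ in its class. After shrinking the neighbourhood, $(\mathcal W,\sum b_i\Sigma_i+\Theta)$ is klt and has simple normal crossings over it. By~\cite[Theorem~1.8]{HMX}, the volume of the log canonical divisor of such a pair is the same on all closed fibres. On a very general fibre it equals the volume on $W$.
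\end{proof}

\begin{lemma}\label{nef.lem}
Let $D$ be the log canonical divisor of a $\bQ$-factorial projective generalised klt pair on a threefold $V$. Assume that
\[
\vol(D+H)=(D+H)^3>0
\]
for every ample $\bR$-divisor $H$. Then $D$ is nef.
\end{lemma}

\begin{proof}
Suppose not. By the cone theorem, for a general ample $\bR$-divisor $H$ there is $\lambda>0$ such that $L=D+\lambda H$ is nef and vanishes on exactly one extremal ray. Since $L^3>0$, the contraction $g\colon V\to Z$ of this ray is birational, and $L$ is the pull-back of an ample class.

Let $V\dashrightarrow V^+$ be the corresponding flip or divisorial contraction. For $0<s\ll1$ the divisor $L_s=L-sH$ is negative on the ray, and its transform $L_s^+$ is ample on $V^+$. Thus $\vol(L_s)=(L_s^+)^3$, and our assumption gives $(L_s^+)^3=L_s^3$.

In the case of a flip, this contradicts Lemma~\ref{cube.lem}. In the divisorial case, let $E$ be the exceptional divisor. Then $L_s=g^*L_s^++csE$ for a constant $c>0$, and so
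\[
L_s^3-(L_s^+)^3=3c^2s^2\,g^*L_s^+\cdot E^2+c^3s^3E^3.
\]
Recall that $-E$ is $g$-ample. If $g(E)$ is a point, the right hand side is $c^3s^3E^3>0$. If $g(E)$ is a curve, it is $3c^2s^2L\cdot E^2+O(s^3)$, and $L\cdot E^2<0$. In both cases it is nonzero for small $s>0$, a contradiction.
\end{proof}

\subsection{Boundedness of ample models}

\begin{theorem}\label{fam.thm}
Let $\cP\subset[0,1)^m\times\bR_{\geq0}^k$ be a compact rational polytope. Consider the admissible points $t$ and the points $p\in\cP$ for which $D_p$ is big on $W_t$. The ample models of the divisors $D_p|_{W_t}$ form a bounded family.
\end{theorem}

\begin{proof}
We argue by induction on $\dim\cP$, for all families at once. For fixed $\cP$ we use Noetherian induction on $T$, so it is enough to prove boundedness over a dense open subset of $T$. For this purpose we may replace $T$ by a smooth variety with a dominant quasi-finite morphism to $T$. We refer to this operation as \emph{shrinking} $T$. We may assume that there is an admissible point.

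As $\cP$ is compact, it suffices to fix $p\in\cP$ and to prove boundedness for the parameters in some neighbourhood of $p$, after shrinking $T$. If $D_p$ is not pseudo-effective on $W$, the same holds for nearby parameters. By Lemma~\ref{inv.lem} there are then no ample models to consider. We therefore assume that $D_p$ is pseudo-effective on $W$.

\step{1}{We construct a minimal model of the generic fibre and spread it out.}
By (M3), a $D_p$-MMP on $W$ ends with a $\bQ$-factorial model $V$ on which $D_p$ is nef. Choose a rational polytope $\cP'\subset\cP$ which is a neighbourhood of $p$ in $\cP$, and so small that each step of this MMP is $D_q$-negative for all $q\in\cP'$. Let $D_q^V$ be the transform of $D_q$.

Take a common resolution $u\colon U\to W$, $\pi\colon U\to V$ which is a log resolution of $(W,\Sigma)$. Let $E$ be the reduced exceptional divisor of $u$. Fix a rational number $\theta\in[0,1)$ that is at least every coordinate $b_i$ of every point of $\cP$. For $q=(b,c)$ set
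\[
D_q^U=K_U+\sum b_i\,u_*^{-1}\Sigma_i+\theta E+\sum c_j\,u^*N_j.
\]
For $q\in\cP'$ we then have
\begin{equation}\label{exc.eqn}
D_q^U=u^*D_q+E_q=\pi^*D_q^V+F_q,
\end{equation}
where $E_q\geq0$ is $u$-exceptional and $F_q\geq0$ is $\pi$-exceptional. Both depend affinely on $q$.

After shrinking $T$, these data extend to projective families $\mathcal U\to\mathcal W$ and $\mathcal U\to\mathcal V$ over $T$. We may assume that $\mathcal U$, with its boundary, is log smooth over $T$, that the fibres $V_t$ are normal, and that $u_t$ and $\pi_t$ are birational. We may also assume that~\eqref{exc.eqn} holds on every fibre, with effective exceptional divisors. Consequently, for admissible $t$ and $q\in\cP'$:
\begin{itemize}
\item $D_q^V|_{V_t}$ is the log canonical divisor of a generalised klt pair; and
\item $D_q|_{W_t}$, $D_q^U|_{U_t}$ and $D_q^V|_{V_t}$ have the same volume and, when big, the same ample model.
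\end{itemize}

We may further assume that a basis of $N^1(V)_\bQ$ extends to $\bQ$-Cartier divisors on $\mathcal V$, and that the $\pi$-exceptional prime divisors extend to divisors that are exceptional on each fibre. Together they give a basis of $N^1(U)_\bQ$. The fibres of $\mathcal U\to T$ are smooth and rationally connected, so $\operatorname{Pic}(U_t)_\bQ=H^2(U_t,\bQ)$, and the same dimension count holds on $U$. Hence these divisors restrict to a basis of $\operatorname{Pic}(U_t)_\bQ$ for every $t$. Pushing forward, we see that $V_t$ is $\bQ$-factorial, and that every $\bQ$-divisor class on $V_t$ is the restriction of a $\bQ$-Cartier class on $\mathcal V$.

\step{2}{We write $D_p^V=\sum_{j=1}^nr_jL_j$, where $r_j>0$ and each $L_j$ is Cartier, nef on $V$, and a positive multiple of $D_{p_j}^V$ for a rational point $p_j\in\cP'$.}
This is Shokurov's polytope argument, cf.~\cite{HL}. Let $v_1,\dots,v_e$ be the vertices of $\cP'$, and choose $J>0$ such that all the $JD^V_{v_i}$ are Cartier. For each extremal ray of $V$ that is negative for some vertex, take a curve $C$ of minimal degree in it. By (M1), the integer vector $(JD_{v_i}^V\cdot C)_i$ has all entries at least $-6J$. By Dickson's lemma, the set of these vectors has finitely many minimal elements.

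For $q\in\cP'$, the divisor $D_q^V$ is nef on $V$ if and only if it is non-negative on the corresponding finitely many curves. Thus the nef parameters form a rational polytope containing $p$. Write $p$ as a convex combination, with positive weights, of some of its vertices $p_j$, and clear denominators. After shrinking $T$, the $L_j$ are Cartier on $\mathcal V$.

\step{3}{Each $L_j$ is nef on $V_t$ for every admissible $t$.}
Put $D=D_{p_j}^V$, and let $H$ be an ample $\bQ$-divisor on $V_t$. By Step~1, its class extends to a $\bQ$-Cartier divisor on $\mathcal V$, again denoted by $H$. This divisor is ample on $V$, because ampleness is open.

Apply Lemma~\ref{inv.lem} to $\mathcal U\to T$, with a Cartier multiple of $\pi^*H$ added to the list of nef divisors. Together with~\eqref{exc.eqn}, it gives
\[
\vol(V_t,D+H)=\vol(V,D+H)=(D+H)^3>0.
\]
The last two relations hold because $D+H$ is ample on $V$. The intersection number is the same on $V$ and on $V_t$. By continuity and monotonicity of the volume, the same conclusion holds for every ample $\bR$-divisor $H$ on $V_t$. Lemma~\ref{nef.lem} now shows that $D$ is nef on $V_t$.

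\step{4}{The ample models for the parameter $p$ are bounded.}
By Lemma~\ref{inv.lem}, we may assume that $D_p$ is big on $W$. Then $L=\sum L_j$ is nef and big on $V$. It is a positive multiple of $D^V_q$ for a rational point $q\in\cP'$, so it is semiample by (M2). After shrinking $T$, it defines a morphism $\mathcal V\to\mathcal X$ over $T$ such that $X_t$ is the ample model of $L|_{V_t}$ for all $t$.

For admissible $t$, Step~3 shows that $L$ and $D_p^V=\sum r_jL_j$ are nef on $V_t$ and trivial on the same curves. By (M2), $X_t$ is also the ample model of $D_p^V|_{V_t}$. This proves the claim. In particular, it proves the theorem when $\dim\cP=0$.

\step{5}{The ample models for the other parameters near $p$ are bounded.}
Choose $0<s_0<1$ such that $(1-s_0)r_j/s_0\geq8$ for all $j$. The set $(1-s_0)p+s_0\cP'$ is a neighbourhood of $p$ in $\cP$. Each of its points $p'\neq p$ can be written as
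\[
p'=(1-s)p+sq,\qquad0<s\le s_0,
\]
with $q$ in a proper face of $\cP'$. Then
\[
\frac1sD^V_{p'}=D_q^V+\sum\lambda_jL_j,\qquad\lambda_j=\frac{(1-s)r_j}{s}\geq8.
\]
Let $t$ be admissible, with $D_{p'}$ big on $W_t$. By~\eqref{exc.eqn}, the ample model of $D_{p'}|_{W_t}$ is that of $D_q^U+\sum\lambda_j\pi^*L_j$ on $U_t$. By Step~3 and Lemma~\ref{large.lem}, it is also the ample model of the big divisor
\begin{equation}\label{final.eqn}
\Big(D_q^U+8\sum\pi^*L_j\Big)\Big|_{U_t}.
\end{equation}

Consider the family $\mathcal U\to T$, with the Cartier divisors $u^*N_j$ and $\pi^*L_j$. By Step~3, the point $t$ is admissible for this family. As $q$ varies in a proper face of $\cP'$, the coefficients in~\eqref{final.eqn} vary in a compact rational polytope of dimension less than $\dim\cP$. There are finitely many faces, so the inductive hypothesis completes the proof.
\end{proof}

\section{Proofs of the main theorem and its corollaries}

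\begin{proof}[Proof of Theorem~\ref{main.thm}]
Let $X\in\cG(3,\epsilon)$. By Proposition~\ref{compl.prop}, $X$ has a Calabi--Yau structure of index $l\geq2$, where $l$ depends only on $\epsilon$. Choose an ample Cartier divisor $\alpha$ on $X$. Theorem~\ref{pres.thm} gives an $r$-bounded presentation of $\alpha$, with $r$ depending only on $\epsilon$. We use the notation of Definition~\ref{pres.def}.

\step{1}{The variety $X$ is the ample model of an adjoint divisor on $W$ with coefficients in a fixed polytope.}
Let $E$ be the sum of the $\phi$-exceptional prime divisors, and write $B_W=B_W^+-B_W^-$. The divisor $B_W^-$ is $\phi$-exceptional, because $\phi_*B_W\geq0$. For $\delta>0$ put
\[
D=K_W+B_W^++\frac1{4l}E+\frac1lN_1+\delta L.
\]
For $\delta$ small, depending on $X$ and $\alpha$, we can write $D=K_W+\sum b_i\Sigma_i+\sum c_jN_j$ with
\begin{equation}\label{box.eqn}
0\le b_i\le1-\frac1{2l},\qquad0\le c_j\le1.
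\end{equation}
Since $\phi_*L\sim_\bR\alpha$, we have $L\sim_\bR\phi^*\alpha+E'$, where $E'$ is supported on $E$. Since $N_1\sim-l(K_W+B_W)$, it follows that
\[
D\sim_\bR\delta\phi^*\alpha+G,\qquad G=B_W^-+\frac1{4l}E+\delta E'.
\]
The divisor $G$ is $\phi$-exceptional, and it is effective after decreasing $\delta$.

Let $u\colon U\to W$ and $q\colon U\to X$ be a common resolution. By the negativity lemma, $u^*\phi^*\alpha-q^*\alpha$ is effective and $u$-exceptional. It is also $q$-exceptional, because $\phi$ is a birational contraction. Thus $u^*D$ is $\bR$-linearly equivalent to $\delta q^*\alpha$ plus an effective $q$-exceptional divisor. Hence $D$ is big and $X$ is its ample model.

\step{2}{We conclude by Theorem~\ref{fam.thm}.}
The pairs $(W,\Sigma)$, polarised by $A$, are log bounded. Each $N_j$ is the difference of the very ample divisors $K_W+5A+N_j$ and $K_W+5A$, which have bounded degree. The numbers of the $N_j$ and of the components of $\Sigma$ are bounded as well. After stratifying the relevant Hilbert schemes and making finite base changes, we see that the data $(W,\Sigma_i,N_j)$ occur as admissible fibres of finitely many families of the kind considered in \S\ref{fam.sect}. All fibres of these families are rationally connected, since this property is invariant in smooth projective families. Applying Theorem~\ref{fam.thm} to each family, with the polytope~\eqref{box.eqn}, shows that $X$ is bounded.
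\end{proof}

\begin{proof}[Proof of Corollary~\ref{log.cor}]
The fibres of a projective morphism of complex schemes of finite type have finitely many homeomorphism types~\cite{Ver}. This gives the first statement. For the second, let $A$ be a very ample divisor of bounded volume on $X$. Since $M\cdot A^2\geq0$, adjunction on a general complete intersection curve gives
\[
\tau\,(\Supp B)\cdot A^2\le B\cdot A^2\le-K_X\cdot A^2\le2A^3+2.
\]
Thus $\Supp B$ has bounded degree, and $(X,B)$ is log bounded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fibr.cor}]
If $\dim Z>0$, Theorem~\ref{base.thm} gives $Z\in\cG(\dim Z,\delta)$, where $\delta$ depends only on $d$ and $\epsilon$. Hence $Z$ is bounded, by Theorem~\ref{main.thm} if $\dim Z=3$ and by Theorem~\ref{codim.thm} if $\dim Z\le2$. In all cases, Theorem~\ref{fano.thm} applies to $X\to Z$ with $L=0$.
\end{proof}

\end{document}
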